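\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\ii{\mathrm i}\def\ee{\mathbf e}
\def\Ec{\mathcal E}\def\Lc{\mathcal L}\def\Tc{\mathcal T}\def\Qc{\mathcal Q}
\def\Zl{\Z_{\mathrm{loc}}}
\def\Gh{\widehat\Gamma}
\let\ka\kappa \let\eps\varepsilon \let\la\lambda \let\al\alpha \let\si\sigma
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Gamma conjecture II for quiver varieties]
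{Lefschetz thimbles, equivariant $K$-theory,\\ and Gamma conjecture II for quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gamma class assigns to every class in the equivariant $K$-theory of a
Nakajima quiver variety a solution of the equivariant quantum differential
equations. As the parameter $\ka$ of the equations tends to zero, solutions
split according to their exponential asymptotics. We prove that this splitting
comes from a semiorthogonal decomposition of the integral equivariant
$K$-theory. This is the $K$-theoretic statement of Gamma conjecture II,
transferred from Fano manifolds to quiver varieties. It holds for every quiver,
every contracting $\C^\times$-action scaling the arrows, and all K\"ahler
parameters off finitely many walls. In particular, it holds for cotangent
bundles of partial flag varieties.
\end{abstract}

\keywords{Quiver varieties, quantum differential equation, Gamma class, Stokes structure}
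\subjclass[2020]{14N35, 14J33, 33C70, 39A45}

\maketitle

{\small\tableofcontents\par}

\section{Introduction}

In \cite{TV2}, V.\,Tarasov and A.\,Varchenko consider the cotangent bundle of a
partial flag variety and attach a hypergeometric solution of its equivariant
quantum differential equations to every equivariant $K$-theory class $E$. Their
Gamma theorem computes the leading term of the solution at large volume. It is
given by the Gamma class and the Chern character of $E$.

This is one of the two sides of the Gamma conjectures. For a Fano manifold, the
conjectures of \cite{D,KKP,GGI,SS} compare two structures on the space of
solutions. The first is the lattice defined by the Gamma class. The second is
the decomposition by exponential asymptotics as the parameter $\ka$ of the
equations tends to zero. Gamma conjecture II predicts that the second structure
is defined over the first. See \cite{I,GGI,HKLS} for some known cases, and
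\cite{TV3} for an equivariant version for projective spaces.

A holomorphic symplectic variety has $c_1=0$, and its nonequivariant solutions
have no exponential asymptotics. Such asymptotics reappear in the equivariant
theory. There $\ka\to0$ is the semiclassical limit, which is governed by the
Bethe ansatz, see \cite{TV1,AO}. The counterpart of Gamma conjecture II is thus
the statement that the semiclassical solutions correspond to integral
$K$-theory classes.

We prove this statement for all Nakajima quiver varieties $X$. Let
$S=\C^\times$ scale the arrows of the quiver so that it contracts the
affinization of $X$. Let $h$ be the equivariant parameter, and $s=h/\ka$. Let
$K_u\subset K_S(X)$ consist of the classes whose normalized solutions behave as
$e^{us}$ when $s\to\infty$ in a sector of opening greater than $\pi$. The main
result, Theorem~\ref{main}, says that
\[
K_S(X)=\bigoplus_{u}K_u
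\]
over the integers, and that the decomposition is semiorthogonal for the
equivariant Euler form. The fixed points of $X$ need not be isolated, and no
semisimplicity is assumed.

The difficulty is that the Bethe ansatz integrals are resonant. Their poles
collide, and their saddle points may be degenerate or singular. We do not analyze
the saddle points. We deform the solutions to Euler integrals with generic
exponents over the complement of a toric arrangement, where every integral cycle
decomposes into thimbles. A Phragm\'en--Lindel\"of argument shows that each
thimble separately survives the return to resonance and satisfies the equations
of $X$. Its $K$-theory class is then read off from a localization formula.

The toric arrangement is the mirror of a hypertoric variety introduced by
M.\,McBreen and D.\,Shenfeld \cite{MS}. Cycles whose periods are prescribed
Gamma series are familiar from the theory of $A$-hypergeometric functions
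\cite{GKZ,MH}. The decomposition into thimbles goes back to F.\,Pham \cite{P},
and its comparison with the Gamma lattice in the toric case is due to
H.\,Iritani \cite{I}. A different integrality property, that of the monodromy in
the K\"ahler parameters, is the subject of a conjecture of R.\,Bezrukavnikov and
A.\,Okounkov, see \cite{O2,TV4}. We do not use it.

Our result concerns $K$-theory, and we do not lift the decomposition to the
derived category. Since we work with a one-parameter group, the ratios of the
equivariant parameters are rational.

Section~\ref{sQ} collects the known facts on quiver varieties that we need. The
main theorem is stated in Section~\ref{sM}. Section~\ref{sE} constructs the
Euler integrals. The two key steps, an integrality criterion and the
decomposition into thimbles, occupy Sections~\ref{sI} and~\ref{sT}. They are
combined in Section~\ref{sP}.

\section{Quiver varieties and quantum differential equations}\label{sQ}

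\subsection{Notations}
Write $\ii=\sqrt{-1}$ and $\ee(x)=e^{2\pi\ii x}$. Fix a finite quiver with
vertex set $Q_0$, a dimension vector $\mathbf v$, and a framing vector
$\mathbf w$. Loops and multiple arrows are allowed. We regard the framing as an
extra vertex of dimension one, joined to each vertex $j$ by $\mathbf w_j$
arrows. Let $V$ be the space of representations of the doubled framed quiver,
$G=\prod_j GL_{\mathbf v_j}$, and $\mu:V\to\mathfrak g^*$ the moment map. Fix
$\theta\in\Z^{Q_0}$ such that $\theta\cdot\beta\ne0$ for all dimension vectors
$0<\beta\le\mathbf v$. The quiver variety
\[
X=\mu^{-1}(0)/\!\!/_\theta\,G
\]
is smooth. We assume that it is nonempty and write $\dim X=2n$.

Let $T\subset G$ be the diagonal torus, $r$ its rank, $t=(t_1,\dots,t_r)$ the
coordinates on its Lie algebra, and $W$ the Weyl group. The letter $\al$ denotes
roots of $G$. The $t_a$ serve as Chern roots of the tautological bundles. Let
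$D_j$ be the first Chern class of the $j$-th tautological bundle.

Let $S=\C^\times$ scale the arrows with integer weights. We assume that the
weights of any two opposite arrows add up to the same number $m$, and that
\begin{equation}\label{pos}
\text{every oriented cycle of the doubled framed quiver has positive weight.}
\end{equation}
Then $m>0$ and $c_1^S(TX)=nmh$, where $h$ generates $H^*_S(pt)$. The fixed loci
of $S$ in $X$ and in the smooth toric variety $M=V/\!\!/_\theta\,T$ are compact.

\subsection{Equivariant cohomology and $K$-theory}
Let $K=K_S(X)$. It is a module over $K_S(pt)=\Z[y^{\pm1}]$, where $c_1(y)=h$.
Set
\[
\Zl=\Z[y^{\pm1}]\bigl[(y^k-1)^{-1},\ k\ge1\bigr].
\]
The equivariant Euler characteristic $\chi$ takes values in $\Zl$. Its expansion
in powers of $y^{-1}$ is the character of the cohomology. The constant term of
the expansion of $\chi(E^\vee\otimes F)$ is the {\it equivariant Euler form}
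\[
\langle E,F\rangle=\sum_k(-1)^k\dim\operatorname{Ext}^k(E,F)^S .
\]

We use two known facts. First, the rings $H^*_S(X)$ and $K$ are generated by
tautological classes. This is the equivariant form of Kirwan surjectivity
\cite[Section~1]{MN}; the constructions of that paper are $S$-equivariant. Thus
every $E\in K$ is represented by a $W$-invariant Laurent polynomial $E(t)$ in
$\ee(t_1),\dots,\ee(t_r),y$ with integer coefficients.

Second, the diagonal of every component $C$ of $X^S$ decomposes into external
products. Hence $K(C)$ is free of finite rank $b_C$, its Euler form is
unimodular, and $K(C)\otimes\C\simeq H^*(C)$, see \cite[Section~7]{N} and
\cite[Section~3]{MN}. By the Bia\l ynicki-Birula decomposition, $K$ and
$H^*_S(X)$ are free of rank $N=\sum_Cb_C$ over $\Z[y^{\pm1}]$ and $\C[h]$,
respectively. Fix a basis $E_1,\dots,E_N$ of $K$ and a homogeneous basis
$\gamma_1,\dots,\gamma_N$ of $H^*_S(X)$.

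For $s\ne0$, set $H_s=H_S^*(X)/(h-s)$. By localization, $H_s\simeq H^*(X^S)$. It
carries the pairing $(a,b)=\int_Xab$. For a bundle $E$ with equivariant Chern
roots $x_a$, put $\ch E=\sum_a\ee(x_a)\in H_s$. In particular, we identify $y$
with $\ee(s)$. Let $\Gh=\prod\Gamma(1+\delta)$, the product over the equivariant
Chern roots $\delta$ of $TX$.

\begin{lem}\label{BB}
{\rm(i)} The determinant of the matrix
$\mathsf G=\bigl(\chi(E_i^\vee\otimes E_j)\bigr)$ is invertible in $\Zl$ and
tends to $\pm1$ as $y\to\infty$.

{\rm(ii)} The function $\mathsf D_0(s)=\det\bigl((\Gh\ch E_i,\gamma_j)\bigr)$
has neither zeros nor poles for $\re s>0$.
\end{lem}

\begin{proof}
Let $k$ run over the weights of the normal bundle of $C$. The restriction
$K\to K_S(X^S)$ is triangular in a basis supported on the closures of the
attracting sets. Up to a unit, its determinant is
$\prod_C\prod_{k<0}(1-y^{-k})^{b_C}$. The corresponding determinant in
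cohomology is a monomial in $h$. Therefore
\[
\det\mathsf G=\pm\prod_C\biggl(\frac{\prod_{k<0}(1-y^{k})}{\prod_{k>0}(1-y^{-k})}\biggr)^{b_C},
\]
and, up to a monomial in $s$ and $y$,
\[
\mathsf D_0(s)=\prod_C\Bigl(\,\prod_{k>0}\Gamma(1+ks)\,
\prod_{k<0}\Gamma(1+ks)(1-y^{-k})\Bigr)^{b_C}.
\]
Both statements follow.
\end{proof}

\subsection{Vertex functions}
Let $q=(q_j)_{j\in Q_0}$ be the K\"ahler parameters, and
$q^{D}=\prod_jq_j^{D_j}$. Power series in $q$ are taken over effective quasimap
degrees. Set
\[
\Phi(t)=\frac{\prod_w\Gamma(w)}{\Gamma(ms)^r\prod_\al\Gamma(\al)\,\Gamma(\al+ms)}\,,
\]
where $w$ runs over the weights of $T\times S$ in $V$, evaluated at $h=s$.

The next theorem summarizes the facts from quasimap theory that we use. See
\cite{O1,AO,AFO} for quiver varieties, and \cite{CK,W,DKK} for the cohomological
formulation.

\begin{thm}\label{known}
There are an operator $L(\ka)=1+O(q)$ on localized equivariant cohomology,
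homogeneous of degree zero, and series $V^f$ for $f\in\C[t]^W$, called the vertex
functions with descendants, with the following properties.
\begin{enumerate}
\item[(i)] We have $(L(\ka)a,L(-\ka)b)=(a,b)$. The operator $L(\ka)q^{-D/\ka}$
is a fundamental solution of the quantum differential equations
\begin{equation}\label{qde}
\ka\,q_j\frac{\partial\Psi}{\partial q_j}+C_j\Psi=0,\qquad j\in Q_0,
\end{equation}
where the $C_j$ are endomorphisms of $H^*_S(X)[\ka][[q]]$ of degree one.
\item[(ii)] We have $(a,V^f)=(L(\ka)a,\hat f)$, where
$\hat f\in H^*_S(X)[\ka][[q]]$ has the same degree as $f$.
\item[(iii)] Let $\ka=1$ and $h=s\notin\R$. For every $a\in H_s$, represented
by a symmetric function $a(t)$,
\begin{equation}\label{ab}
(\Gh\,a,\,q^{-D}V^f)=\frac1{|W|}\sum_{d\in\Z^r}\int_M
a(t)\,\prod_ww\,\cdot\,\bigl(q^{-D}\Phi f\bigr)(t-d).
\end{equation}
\end{enumerate}
\end{thm}

Part (ii) is the factorization of the capped vertex. Part (iii) is the
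localization formula for the vertex. Its term with $d=0$ is the usual
abelianization formula for integrals over $X$.

By homogeneity, we set $\ka=1$ and $h=s$ from now on. The limit $\ka\to0$ becomes
the limit $s\to\infty$. For $E\in K$, define a solution of \eqref{qde} and its
{\it components} by
\[
\Psi_E=L\,q^{-D}\bigl(\Gh\ch E\bigr),\qquad
I_E^f(s,q)=(\Psi_E,\hat f)=(\Gh\ch E,\,q^{-D}V^f).
\]
The $\Psi_E$ also satisfy the difference equation in $s$ given by the shift
operator of $S$, cf.~\cite[Chapter~8]{MO}. We call a combination
$\sum_ig_i(s)\Psi_{E_i}$ with meromorphic $1$-periodic coefficients a
{\it joint solution}.

\begin{example}
For a linear quiver framed at the last vertex, $X$ is the cotangent bundle of a
partial flag variety. Up to normalization, $q^{-D}\Phi$ is the master function
of \cite{TV2}, and the $I_E^f$ with $f$ a weight function are the Jackson
integrals considered there. The scaling of the cotangent fibers corresponds to
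$z_1=\dots=z_n=0$ in the notation of \cite{TV2}. Other choices of $S$ give all
$z_a,h$ with $z_a/h\in\Q$ and $|z_a-z_b|<|h|$.
\end{example}

\begin{rem}
We use the quasimap normalization of \eqref{qde}. A scalar gauge factor
$e^{sg(q)}$, such as the one appearing in \cite{TV2}, only translates all the
exponents defined below by $g(q)$.
\end{rem}

\section{Gamma theorem at $\ka=0$}\label{sM}

\subsection{Exponents}
Fix an angle $\phi\in(-\pi/2,\pi/2)$. We say that a function $\psi(s)$
{\it has exponent} $u\in\C$ if, for some $\eta>0$, it is holomorphic for large
$|s|$ in the sector $|\arg s-\phi|\le\pi/2+\eta$ and satisfies there
\[
e^{-us}\psi(s)=O(e^{\delta|s|})\qquad\text{for every }\delta>0.
\]
A joint solution has exponent $u$ if all its components, divided by
$\Gamma(ms)^n$, have exponent $u$. The normalizing factor accounts for the
equivariant first Chern class of $X$.

Define the {\it height} of $u$ by $\hgt u=\im(e^{\ii\phi}u)$. On the two rays
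$s=\mp\ii\rho e^{\ii\phi}$, $\rho>0$, we have
\begin{equation}\label{rays}
|e^{us}|=e^{\pm\rho\hgt u},\qquad |y|=e^{\pm2\pi\rho\cos\phi}.
\end{equation}

\begin{lem}\label{PL}
Let $\psi=\psi_1+\dots+\psi_l$, where $\psi_k$ has exponent $u_k$ and the $u_k$
are distinct.
\begin{enumerate}
\item[(i)] If $\psi=0$, then all $\psi_k=0$.
\item[(ii)] Assume that $|\hgt u_j-\hgt u_k|<2\pi\cos\phi$ for all $j,k$. If
$\psi/(y-y_0)$ is holomorphic for large $|s|$ in the sector for some
$y_0\in\C^\times$, then $\psi=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a holomorphic function of exponential type on a closed half-plane.
Suppose that it is $O(e^{c_\pm\rho})$ on the two boundary rays, where
$c_++c_-<0$. Then it is zero. Indeed, by the Phragm\'en--Lindel\"of principle,
its product with a suitable exponential is bounded and decays exponentially
along the boundary. We apply this to a half-plane $\re(e^{-\ii\phi}s)\ge R$.

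(i) After a small change of $\phi$, the heights are distinct. Let $u_1$ have the
largest height and $u_2$ the next one. Since $\psi_1=-\psi_2-\dots-\psi_l$,
formula \eqref{rays} gives for $\psi_1$ the rates $c_+=\hgt u_2+\delta$ and
$c_-=-\hgt u_1+\delta$. Hence $\psi_1=0$, and we continue by induction.

(ii) The function $|y-y_0|$ is bounded below outside small discs around its
zeros. So the quotient has exponential type by the maximum principle. Its rates
are $c_+=\max\hgt u_k-2\pi\cos\phi+\delta$ and $c_-=-\min\hgt u_k+\delta$.
\end{proof}

\subsection{Main theorem}
Let $\Qc$ be the universal cover of
\[
\{q\in(\C^\times)^{Q_0}\mid q^\beta\ne\pm1\ \text{ for }0<\beta\le\mathbf v\}.
\]
We will see in Lemma~\ref{res} that the series $I^f_E$ converge at large volume
and continue to holomorphic functions of $q\in\Qc$ and $s\notin(-\infty,1]$. For
fixed $q\in\Qc$ and $\phi$, set
\[
K_u=\{E\in K\mid \Psi_E\text{ has exponent }u\}.
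\]
This is a subgroup of $K$, and $K_{u+2\pi\ii}=yK_u$.

In Section~\ref{ssE} we attach to $q$ a set $\Sigma\subset\C$, which is a finite
union of cosets of $2\pi\ii\Z$. It consists of the logarithms of the atypical
values of an explicit master function. We call $\phi$ {\it admissible} if
distinct points of $\Sigma$ have distinct heights. The other angles form a
discrete subset of $(-\pi/2,\pi/2)$.

\begin{thm}\label{main}
Let $q\in\Qc$ and let $\phi$ be admissible.
\begin{enumerate}
\item[(i)] The groups $K_u$ are free of finite rank, $K_u=0$ for
$u\notin\Sigma$, and
\[
K_S(X)=\bigoplus_{u\in\Sigma}K_u .
\]
\item[(ii)] If $\hgt u>\hgt u'$, then $\langle K_u,K_{u'}\rangle=0$. The
restriction of the equivariant Euler form to each $K_u$ is unimodular.
\item[(iii)] The joint solutions with exponent $u$ are exactly the $\Psi_E$ with
$E\in K_u\otimes_\Z\C$.
\end{enumerate}
\end{thm}

Theorem~\ref{main} is proved in Section~\ref{sP}. In the semisimple situation it
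takes the familiar form of Gamma conjecture II.

\begin{cor}
Suppose that $N$ nonzero joint solutions have exponents $u_1,\dots,u_N$ that are
distinct modulo $2\pi\ii$ and ordered by increasing height. Then these solutions
are constant multiples of $\Psi_{F_1},\dots,\Psi_{F_N}$, where $F_1,\dots,F_N$
is a basis of $K_S(X)$ over $\Z[y^{\pm1}]$. Moreover,
$\langle F_j,F_j\rangle=\pm1$, and $\langle F_j,F_k\rangle=0$ for $j>k$. \qed
\end{cor}

\begin{example}
Let $X=T^*\mathbb P^1$, with $S$ scaling the fibers. Then $m=n=1$ and
\[
\frac{I^1_{\mathcal O}(s,q)}{\Gamma(s)}
=\int_0^\infty\bigl(1+q+\sqrt q\,(x+x^{-1})\bigr)^{-s}\,\frac{dx}x\,.
\]
For $\mathcal O(1)$ one replaces $\log q$ by $\log q-2\pi\ii$. Take
$\log q=\ii\xi$ with $0<\xi<\pi$, and $\phi=0$. Then $\mathcal O$ and
$\mathcal O(1)$ have the exponents
\[
-\ii\xi/2-\log\bigl(2+2\cos(\xi/2)\bigr),\qquad
\pi\ii-\ii\xi/2-\log\bigl(2-2\cos(\xi/2)\bigr).
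\]
In the order of increasing height, the groups $K_u$ are generated by
\[
\dots,\ \mathcal O,\ \mathcal O(1),\ y\,\mathcal O,\ y\,\mathcal O(1),\ \dots
\]
\end{example}

\section{Master function and Euler integrals}\label{sE}

\subsection{Gamma series of a graph}
Consider the following graph with vertices $0,1,\dots,r$, and put $t_0=0$. Every
matrix entry of an arrow, together with the dual entry of the opposite arrow,
gives an edge $e$. The two entries have weights $m_e^\pm s\pm\la_e(t)$, where
$\la_e=t_a-t_b$ and $m_e^++m_e^-=m$. The edge joins $a$ and $b$. Let $\Ec_0$ be
the set of these edges. In addition, every positive root $\al=t_a-t_b$ gives an
edge $e$ with $\la_e=\al$. Let $\Ec_1$ be the set of root edges, and
$\Ec=\Ec_0\sqcup\Ec_1$. Then
\begin{equation}\label{dim}
n=|\Ec_0|-2|\Ec_1|-r .
\end{equation}

Introduce independent variables $\eps=(\eps_e^\pm)_{e\in\Ec}$ and the affine
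functions
\[
w_e^\pm(t)=A_e^\pm\pm\la_e(t),\qquad
A_e^\pm=\begin{cases}m_e^\pm s+\eps_e^\pm,& e\in\Ec_0,\\
1-ms+\eps_e^\pm,& e\in\Ec_1.\end{cases}
\]

Let $\Tc$ be the set of spanning trees. For $\tau\in\Tc$, the $\la_e$ with
$e\in\tau$ form a basis of the character lattice of $T$. The coordinates of
$\theta$ in this basis have the form $\pm\theta\cdot\beta$, so they are nonzero.
For $e\in\tau$, call $w_e^+$ {\it selected} if the corresponding coordinate is
positive, and call $w_e^-$ selected otherwise. For $k\in\Z_{\ge0}^\tau$, let
$t_{\tau,k}$ be the point where the selected functions equal $-k_e$. Put
$t_\tau=t_{\tau,0}$.

Let $\Lambda_0=\Z[\ee(\eps_e^\pm)^{\pm1}]$ and $\Lambda=\Lambda_0[y^{\pm1}]$.
Let $R$ be obtained from $\Lambda$ by inverting the binomials
\begin{equation}\label{bin}
1-\ee(A_e^++A_e^-)\quad(e\in\Ec),\qquad
1-\ee\bigl(w_e^\pm(t_\tau)\bigr)\quad(\tau\in\Tc,\ e\notin\tau).
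\end{equation}
For $c=(c_\tau)\in R^\Tc$, $P\in\C[t]$, and $z\in\C^r$, define
\begin{equation}\label{Z}
Z_c(P)=4^{-m|\Ec_1|s}\sum_{\tau\in\Tc}c_\tau\sum_{k\in\Z_{\ge0}^\tau}\,
\Res_{t=t_{\tau,k}}\ e^{-z\cdot t}P(t)\prod_{e\in\Ec}B\bigl(w_e^+(t),w_e^-(t)\bigr).
\end{equation}
Here $B$ is the beta function, and the residue is taken with respect to the
selected functions. Notice that $Z_c(P)=P(-\partial_z)Z_c(1)$. We say that $z$
is {\it at large volume} if $\re z$ is within distance one of $-\ell\theta$ with
$\ell$ sufficiently large.

\subsection{Euler integrals}\label{ssE}
Regard the $\la_e$ as vectors in $\Z^r$, and set
\[
Y_z=\Bigl\{x\in(\C\setminus\{0,-1\})^\Ec\ \Big|\ \prod_ex_e^{\la_e}=e^z\Bigr\}.
\]
This is a smooth affine variety of dimension $\nu=|\Ec|-r$. For any tree $\tau$,
the $x_e$ with $e\notin\tau$ are coordinates on $Y_z$. The form
$\omega=\bigwedge_{e\notin\tau}dx_e/x_e$ does not depend on $\tau$ up to sign.
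Define the {\it master function}
\[
\si=\prod_{e\in\Ec_0}\frac{x_e^{m_e^+}}{(1+x_e)^m}\
\prod_{e\in\Ec_1}\Bigl(\frac{(1+x_e)^2}{4x_e}\Bigr)^m
\]
and the multivalued function
\[
U=4^{-m|\Ec_1|s}\prod_{e\in\Ec}x_e^{A_e^+}(1+x_e)^{-A_e^+-A_e^-}=\si^sU_0 .
\]
The factor $U_0$ does not depend on $s$. The branches of $U$ define a local
system $\Lc$ of free $\Lambda$-modules of rank one.

By \cite{V}, the map $\si:Y_z\to\C^\times$ is a locally trivial fibration
outside a finite set of {\it atypical values}. Let $\Sigma\subset\C$ be the set
of their logarithms.

\begin{rem}
Put $m_e^\pm=-m$ for $e\in\Ec_1$. In terms of Lagrange multipliers $t$, the
critical points of $\si$ are given by $x_e=(m_e^++\la_e(t))/(m_e^--\la_e(t))$.
The equations of $Y_z$ then become the Bethe ansatz equations of $X$. Atypical
values may also come from infinity.
\end{rem}

Let $\Omega$ be the universal cover of the set of all $z$ such that
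$\prod_{a\in J}e^{z_a}\ne\pm1$ for every nonempty $J\subset\{1,\dots,r\}$. We
fix a lift of the large volume region to $\Omega$.

\begin{lem}\label{triv}
The varieties $Y_z$ form a locally trivial family over $\Omega$. The
$\Lambda$-module $H_\nu(Y_z,\Lc)$ has rank $|\Tc|$.
\end{lem}

\begin{proof}
Consider the torus $\prod_ex_e^{\la_e}=e^z$. If $x_e=-1$ for all edges leaving a
set $J$, then $\prod_{a\in J}e^{z_a}=\pm1$. Hence, locally uniformly in $z$,
every point of the torus admits a spanning tree on whose edges $x_e$ is bounded
away from $-1$. Lift a constant vector field on the $z$-space by moving only the
coordinates of such a tree, and glue the lifts by a partition of unity. The
result is bounded in the coordinates $\log x_e$, and its $e$-th component
vanishes near $x_e=-1$. Its flow trivializes the family.

Now set $x_e=-1$ for all $e$ in a given set of edges. The resulting subset of
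the torus is empty if the remaining edges do not connect all the vertices. It is
a point if they form a spanning tree, and a torus of positive dimension
otherwise. So $Y_z$ has Euler characteristic $(-1)^\nu|\Tc|$. The functions
$x_e,1+x_e$ embed $Y_z$ as a closed subvariety of a torus, and $\Lc$ is the
restriction of a generic character. By generic vanishing \cite{GL}, the homology
in degrees other than $\nu$ is torsion.
\end{proof}

For a compact twisted cycle $\gamma\in H_\nu(Y_z,\Lc)$, define its {\it period}
\[
Z_\gamma(P)=P(-\partial_z)\int_\gamma U\omega=\int_\gamma U\,R_P\,\omega .
\]
Here $R_P$ is a regular function on $Y_z$, polynomial in $s$ and $\eps$. It is
obtained by differentiating in the coordinates of one fixed tree. Periods are
holomorphic in $z\in\Omega$ and entire in $s,\eps$.

\begin{prop}\label{per}
The $R$-span of the periods $Z_\gamma$ is the set of all $Z_c$, $c\in R^\Tc$.
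\end{prop}

\begin{proof}
Let $z$ be at large volume, and fix $\tau$. Reversing an edge $e$ replaces $x_e$
by $1/x_e$ and interchanges $w_e^+$ and $w_e^-$. So we may assume that $w_e^+$
is selected for all $e\in\tau$.

Let each $x_e$ with $e\notin\tau$ run over a fixed Pochhammer loop around $0$
and $\infty$. Then the $x_e$ with $e\in\tau$ are uniformly small. We obtain a
compact twisted cycle $\delta_\tau$. For $e\in\tau$, expand
\[
x_e^{A_e^+}(1+x_e)^{-A_e^+-A_e^-}=\sum_{k\ge0}\,\Res_{\la=-A_e^+-k}
B(A_e^++\la,A_e^--\la)\,x_e^{-\la}.
\]
On $Y_z$ we have
$\prod_{e\in\tau}x_e^{-\la_e(t)}=e^{-z\cdot t}\prod_{e\notin\tau}x_e^{\la_e(t)}$.
Integrate term by term using Pochhammer's formula for the beta function. For a
suitable branch and orientation, we get $Z_{\delta_\tau}=Z_c$, where $c$ is
supported at $\tau$ and
\[
c_\tau=\prod_{e\notin\tau}\bigl(1-\ee(w_e^+(t_\tau))\bigr)\bigl(1-\ee(w_e^-(t_\tau))\bigr).
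\]
This is a unit of $R$, so every $Z_c$ lies in the $R$-span of the periods. The
computation also shows that the series \eqref{Z}, multiplied by a product of
binomials \eqref{bin}, converges at large volume locally uniformly in $s,\eps$.

Let $\delta_\tau^\vee$ be the same cycles with coefficients in the dual local
system. The cycles of different trees are disjoint, since $|\log|x_e||$ is large
on $\delta_\tau$ exactly for $e\in\tau$. Near $\delta_\tau$, both $Y_z$ and $\Lc$
are products of one-dimensional factors. For a Pochhammer loop with monodromies
$a,b$, the intersection number with its dual is $(1-a)(1-b)(1-ab)$ up to a signed
monomial, see \cite{AK}. Thus the intersection matrix
$(\delta_\tau\cdot\delta_{\tau'}^\vee)$ is diagonal and invertible over $R$.

By Lemma~\ref{triv}, the $\delta_\tau$ form a basis over the fraction field of
$\Lambda$. The coordinates of any $\gamma$ in this basis are
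$(\gamma\cdot\delta^\vee_\tau)/(\delta_\tau\cdot\delta^\vee_\tau)\in R$.
Finally, torsion classes have zero periods.
\end{proof}

Thus every $Z_c(P)$ continues to $\Omega$, with poles only on the zeros of the
binomials \eqref{bin}. At a given $z\in\Omega$, the $Z_c(P)$ for all $P$
determine the Taylor series of $Z_c(1)$. This gives the following principle.

\begin{lem}\label{taylor}
Let a linear relation among the $Z_c(P)$ have coefficients independent of $z$
and $P$. If it holds for all $P$ at one point $z\in\Omega$, then it holds on
$\Omega$. The same is true for the absence of a pole along a given hypersurface
in the $(s,\eps)$-space, and for relations among restrictions to $\eps=0$. \qed
\end{lem}

\subsection{Return to resonance}
For $E\in K$, choose a representative $E(t)$, and let $c(E)_\tau\in R$ be the
value at $t_\tau$ of the $\Z^r$-periodic function
\begin{equation}\label{cE}
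E(t)\prod_{\al=t_a-t_b>0}\bigl(\ee(t_a)-\ee(t_b)\bigr)\
\prod_{e\in\Ec_1}\frac{(1-\ee(w_e^+))(1-\ee(w_e^-))}{1-\ee(A_e^++A_e^-)}\,.
\end{equation}
Define a map $\Qc\to\Omega$ by setting $z_a=\log q_j+\pi\ii(\mathbf v_j-1)$
whenever $t_a$ belongs to the vertex $j$. The set $\Sigma$ of
Theorem~\ref{main} is the one attached to this $z$. Put
$\Delta=\prod_{\al>0}\al$.

\begin{lem}\label{res}
The function $Z_{c(E)}(P)$ is holomorphic near every point with $\eps=0$ and
$s\notin(-\infty,1]$. Denote by $Z_E(P)$ its restriction to $\eps=0$. On $\Qc$,
the functional $Z_E$ is skew-symmetric under $W$, and for $f\in\C[t]^W$,
\begin{equation}\label{ZI}
Z_E(f\Delta)=\mathrm{const}\cdot
\biggl(\frac{\Gamma(2ms-1)}{4^{ms}\,\Gamma(ms)^2}\biggr)^{|\Ec_1|}\,
\frac{I_E^f}{\Gamma(ms)^n}\,,
\end{equation}
where the constant is nonzero and does not depend on $E$ or $f$.
\end{lem}

\begin{proof}
By Lemma~\ref{taylor}, we may work at large volume. The function \eqref{cE}
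vanishes at $t_\tau$ if $\tau$ contains a root edge. So only the trees
$\tau\subset\Ec_0$ contribute. For a root edge, the reflection formula gives
\begin{equation}\label{refl}
\frac{(1-\ee(w_e^+))(1-\ee(w_e^-))}{1-\ee(A_e^++A_e^-)}\,B(w_e^+,w_e^-)
=\frac{-2\pi\ii\,\Gamma(1-A_e^+-A_e^-)}{\Gamma(1-w_e^+)\,\Gamma(1-w_e^-)}\,.
\end{equation}
Hence $Z_{c(E)}(P)$ is a sum of residues of
$\prod_{e\in\Ec_0}\Gamma(w_e^+)\Gamma(w_e^-)$ times a function that is
holomorphic in all the variables.

Let $(s,\eps)$ tend to $(s_0,0)$, where $s_0\notin(-\infty,1]$. Collect the
finitely many terms whose points $t_{\tau,k}$ tend to a given point $t^0$. Let
$\mathcal W$ be the set of weights of $V$ whose values at $(t^0,s_0)$ are
nonpositive integers. It contains no oriented cycle, because by \eqref{pos} the
weights along such a cycle add up to a positive multiple of $s_0$. So the smooth
toric variety $\C^{\mathcal W}/\!\!/_\theta\,T$ is compact. The collected terms
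are the fixed point contributions to the integral over this variety of a
holomorphic equivariant class. Their sum is therefore holomorphic at $(s_0,0)$.

The whole series converges uniformly near $(s_0,0)$ after multiplication by a
nonzero holomorphic function. Since each group of terms is holomorphic, the
grouped series itself converges uniformly. This proves the first statement.

The group $W$ acts on the graph, preserves $\theta$ and the points $z$ coming
from $\Qc$, and permutes the variables $\eps$. The function \eqref{cE} is
skew-symmetric under this action. Hence $Z_E$ is skew-symmetric.

To prove \eqref{ZI}, compute the integrals in \eqref{ab} by localization with
respect to the torus scaling all the coordinates of $V$, with equivariant
parameters $A_e^\pm$, and then set $\eps=0$. The fixed points are the trees
$\tau\subset\Ec_0$, and their nonzero contributions are the residues at the
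points $t_{\tau,k}$. It remains to compare the integrands. For that use
\eqref{dim}, \eqref{refl}, and the identity
\[
\al\,\bigl(\ee(t_a)-\ee(t_b)\bigr)
=\frac{-2\pi\ii\,e^{\pi\ii(t_a+t_b)}}{\Gamma(\al)\,\Gamma(-\al)}\,,
\qquad\al=t_a-t_b .
\]
The factors $e^{\pi\ii(t_a+t_b)}$ turn $e^{-z\cdot t}$ into $q^{-D}$.
\end{proof}

In particular, $Z_E$ does not depend on the representative of $E$. By Stirling's
formula, the factor in parentheses in \eqref{ZI} and its inverse grow at most
polynomially in our sectors. Hence $E\in K_u$ if and only if $Z_E(P)$ has
exponent $u$ for all $P\in\C[t]$.

\subsection{Determinants}
For $f_1,\dots,f_N\in\C[t]^W$, consider the matrix
$\mathsf M(s)=\bigl(I^{f_k}_{E_i}(s,q)\bigr)_{k,i}$.

\begin{lem}\label{det}
Fix $q\in\Qc$.
\begin{enumerate}
\item[(i)] One can choose $f_1,\dots,f_N$ so that $\det\mathsf M\ne0$. For such
a choice, $\det\mathsf M$ has finitely many zeros in the half-plane $\re s>1$.
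\item[(ii)] For such a choice and any $P\in\C[t]$, there are $\rho_k\in\C(s)$
with
\begin{equation}\label{rel}
Z_E(P)=\sum_k\rho_k(s)\,Z_E(f_k\Delta)\qquad\text{for all }E\in K.
\end{equation}
\item[(iii)] For such a choice, there are $\rho_{kl}\in\C(s)$ with
\begin{equation}\label{quad}
e^{-\pi\ii nms}\,\chi(E^\vee\otimes F)=\sum_{k,l}\rho_{kl}(s)\,
I_E^{f_k}(-s)\,I_F^{f_l}(s)\qquad\text{for all }E,F\in K.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
At large volume, the functionals $Z_{E_i}$ are linearly independent over the
meromorphic functions of $s$, because $\mathsf D_0\ne0$. By Lemma~\ref{taylor},
they are independent at $q$. By skew-symmetry, they are determined by their
values on the polynomials $f\Delta$. So some $\det\mathsf M$ is nonzero.

We next derive three properties of the series in $q$ from Theorem~\ref{known}.
First, $\mathsf M$ is the product of a matrix over $\C[[q]][s]$ and the matrix
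with entries $(\Psi_{E_i},\gamma_l)$. So the ratio of any two determinants
$\det\mathsf M$ is rational in $s$.

Second, the traces of the $C_j$ are affine in $s$. By Liouville's formula,
$\det\bigl((\Psi_{E_i},\gamma_l)\bigr)=\mathsf D_0(s)\,e^{g_0(q)+sg_1(q)}$. So
the logarithmic $s$-derivative of $\det\mathsf M/\mathsf D_0$ is rational in $s$.

Third, let $\iota:H_{-s}\to H_s$ be induced by multiplying $H_S^{2k}(X)$ by
$(-1)^k$. Homogeneity, Theorem~\ref{known}(i), and the Riemann--Roch formula give
\[
\bigl(\iota\Psi_E(-s),\Psi_F(s)\bigr)
=\int_X\ch(E^\vee\otimes F)\prod_\delta\frac{\pi\delta}{\sin\pi\delta}
=(2\pi\ii)^{2n}e^{-\pi\ii nms}\chi(E^\vee\otimes F).
\]
Therefore the entries of
$e^{\pi\ii nms}\,\mathsf M(s)\,\mathsf G^{-1}\,\mathsf M(-s)^t$ are constant
multiples of the pairings $(\hat f_k,\iota\hat f_l)$. They are rational in $s$.

All three properties survive analytic continuation in $q$. Indeed, for two
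functions $\psi_1,\psi_2$ of $s$, the existence of a nontrivial relation
$p_1\psi_1=p_2\psi_2$ with polynomials of degree at most $d$ is equivalent to the
vanishing of the Wronskian of $s^j\psi_1,s^j\psi_2$, $0\le j\le d$. This identity
can be checked on the series and then holds on $\Qc$.

A function with rational logarithmic derivative has finitely many zeros. So the
second property and Lemma~\ref{BB}(ii) give (i). The first property and Cramer's
rule give (ii). Inverting the matrix in the third property gives (iii).
\end{proof}

\section{Integrality criterion}\label{sI}

Call $c\in R^\Tc$ {\it regular} if no $Z_c(P)$ has a pole along a hypersurface
containing $\{\eps=0\}$. In that case, denote by $Z^0_c(P)$ the restriction to
$\eps=0$. It is meromorphic in $s$.

\begin{prop}\label{int}
Let $c$ be regular. Suppose that at some $q\in\Qc$ the functional $Z_c^0$
satisfies the relations \eqref{rel}. Then $Z_c^0=Z_{E'}$ for some
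$E'\in K\otimes_{\Z[y^{\pm1}]}\Zl$.
\end{prop}

\begin{proof}
Since $\det\mathsf M\ne0$, the relations imply that
\begin{equation}\label{gi}
Z_c^0=\sum_ig_i(s)\,Z_{E_i}
\end{equation}
at $q$, with meromorphic $g_i$. By Lemma~\ref{taylor}, this holds at large
volume. We must show that $g_i\in\Zl$.

Fix a generic $s\notin\R$. Near $\eps=0$, all the terms of the series \eqref{Z}
for $c$ and for the $c(E_i)$ have a common denominator, which is a product of
linear forms in $\eps$. For $t^0\in\C^r$, let $Z_{c,t^0}(P)$ be the finite sum of
those terms for which $t_{\tau,k}=t^0$ at $\eps=0$. We claim that $Z_{c,t^0}(P)$
is regular at $\eps=0$ and that \eqref{gi} holds for these partial sums.

To see this, clear the denominator, expand in $\eps$, replace $z$ by
$z-\ell\theta$, and let $\ell\to\infty$. Each Taylor coefficient is a convergent
series of exponentials $e^{\ell\,\theta\cdot t^0}$ multiplied by polynomials in
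$\ell$. Only finitely many points $t^0$ have $\re(\theta\cdot t^0)$ above a given
bound. By uniqueness of such expansions, the claim holds for the sum over the
points with a given value of $\theta\cdot t^0$.

A given Taylor coefficient involves only finite jets of $P$ at those points, and
the jets can be prescribed independently. Divisibility by the denominator is
checked in each degree in $\eps$ separately. This proves the claim. It also shows
that $P$ may be replaced by any germ holomorphic in $(t,\eps)$ at $(t^0,0)$.

Now sum over all $t^0\in s\Z^r$. Modulo $s\Z$, a function $w_e^\pm$ takes at such
a point the value $0$ if $e\in\Ec_0$, and the value $1$ if $e\in\Ec_1$. Hence the
terms that occur are exactly those with $\tau\subset\Ec_0$ and $k=0$.

For $F\in K$, put $H(t)=F(t)\prod_{\al=t_a-t_b>0}\ee(-t_a)$. Replace $P$ by
\[
(2\pi\ii)^r\,4^{m|\Ec_1|s}e^{z\cdot t}H(t)
\prod_{e\in\Ec_0}\frac1{(1-\ee(-w_e^+))(1-\ee(-w_e^-))}\
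\prod_{e\in\Ec}\frac1{B(w_e^+,w_e^-)}\,.
\]
This function is holomorphic near the points of $s\Z^r$. The sum becomes
\[
\mathsf N_c(F)=\sum_{\tau\subset\Ec_0}
\frac{c_\tau\,H(t_\tau)}{\prod_w\bigl(1-\ee(-w(t_\tau))\bigr)}\ \in R,
\]
where $w$ runs over the functions $w_e^\pm$, $e\in\Ec_0$, that are not selected
by $\tau$. We conclude that $\mathsf N_c(F)$ is regular along $\eps=0$, and that
$\mathsf N_c(F)=\sum_ig_i\,\mathsf N_{c(E_i)}(F)$ there.

The value of $\mathsf N_c(F)$ at $\eps=0$ lies in $\Zl$. Indeed, each binomial
\eqref{bin} has the form $1-g$, where the monomial $g$ contains some
$\ee(\eps_e^\pm)$ to the first power. So $\Lambda/(1-g)$ is a ring of Laurent
polynomials over $\Z$. By regularity, the binomials that do not involve $y$
cancel from the denominator over $\Z$. The remaining ones specialize to $1-y^k$
with $k\ne0$.

For $c=c(E)$, the sum $\mathsf N_c(F)$ is the localization formula for an Euler
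characteristic on $M$. At $\eps=0$, it equals
\[
\frac{\chi\bigl(M,\ EF\prod_{\al>0}(1-\ee(-\al))\prod_\al(1-y^{-m}\ee(\al))\bigr)}
{(1-y^{-2m})^{|\Ec_1|}}
=\frac{\chi(X,E\otimes F)}{(1-y^{-m})^r\,(1-y^{-2m})^{|\Ec_1|}}\,.
\]
Here we used the abelianization formula together with Riemann--Roch, and the fact
that the $W$-average of $\prod_{\al>0}(1-\ee(-\al))$ is
$|W|^{-1}\prod_\al(1-\ee(\al))$.

Thus $\sum_ig_i\,\chi(E_i\otimes F)\in\Zl$ for every $F\in K$. By
Lemma~\ref{BB}(i), all $g_i$ lie in $\Zl$.
\end{proof}

\section{Decomposition into thimbles}\label{sT}

Fix $z\in\Omega$ and an admissible angle $\phi$.

\begin{prop}\label{thim}
There is a monic polynomial $p\in\Lambda_0[y]$ with the following property. Every
period $Z_\gamma$ is a finite sum $\sum_{u\in\Sigma}\psi_u$ of functionals on
$\C[t]$ such that
\begin{enumerate}
\item[(i)] for each $P$, the function $\psi_u(P)$ is holomorphic in $\eps$ and
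has exponent $u$, uniformly for $|\eps|\le1$;
\item[(ii)] $p\,\psi_u$ is the period of a compact twisted cycle.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\widetilde Y=\{(x,\zeta)\in Y_z\times\C\mid e^\zeta=\si(x)\}$. We take
homology with coefficients in the $\Lambda_0$-local system defined by $U_0$. Then
$H_\nu(\widetilde Y)=H_\nu(Y_z,\Lc)$, with $y$ acting by the translation
$\zeta\mapsto\zeta+2\pi\ii$. The map $\zeta:\widetilde Y\to\C$ is a locally
trivial fibration over $\C\setminus\Sigma$. For $\mathcal U\subset\C$, denote by
$\widetilde Y_{\mathcal U}$ the preimage of $\mathcal U$.

Choose a half-plane $\Pi=\{\re\zeta\le-\ell\}$ disjoint from $\Sigma$. Since
$\phi$ is admissible, the rays $u-e^{-\ii\phi}\R_{\ge0}$, $u\in\Sigma$, are
pairwise disjoint. All of them enter $\Pi$. Let $\mathcal D_u$ be a small disc
around $u$, and let $u^*$ be the point where the ray leaves it. The plane
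retracts onto the union of $\Pi$, the discs, and the rays, and the retraction
lifts to $\widetilde Y$. By excision,
\begin{equation}\label{exc}
H_\nu(\widetilde Y,\widetilde Y_\Pi)=\bigoplus_{u\in\Sigma}
H_\nu(\widetilde Y_{\mathcal D_u},\widetilde Y_{u^*}).
\end{equation}
The summands do not depend on the radii of the discs.

For a flat family of $(\nu-1)$-cycles $\xi(\zeta)$ in the fibers, consider the
Gelfand--Leray integral
\[
g_\xi(\zeta)=\int_{\xi(\zeta)}U_0R_P\,\omega/d\zeta .
\]
It is a polynomial in $s$. Its coefficients are $O(e^{C|\zeta|})$ on $\Pi$ for
some $C$, uniformly for $|\eps|\le1$. This is the classical estimate of
\cite{Ni}, and we recall why it is uniform.

The homology of a fiber is finitely generated over $\Lambda_0$. Over a small slit
disc around $\si=0$, generators can be represented by semialgebraic families of
cycles. The volumes of these cycles and the values of regular functions on them
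are bounded by a power of $|\si|^{-1}$, and the arguments of $x_e$ and $1+x_e$
stay bounded. Each turn around $\si=0$ multiplies the generators by a fixed matrix
over $\Lambda_0$. This gives the estimate.

For a class $\varkappa$ in the summand of \eqref{exc} indexed by $u$, set
\[
\psi_\varkappa(P)=\int_\varkappa e^{s\zeta}U_0R_P\,\omega
+\int_{u^*}^{\infty}e^{s\zeta}g_{\partial\varkappa}(\zeta)\,d\zeta .
\]
The second integral is taken along the ray, oriented so that the boundaries
cancel. It converges if $\re(e^{-\ii\phi}s)>C$.

The function $\psi_\varkappa(P)$ does not depend on the radius $\delta$ of
$\mathcal D_u$. It also does not change when the ray is slightly rotated, since
all angles near $\phi$ are admissible. So it is holomorphic for large $|s|$ in a
sector $|\arg s-\phi|\le\pi/2+\eta$. There it is bounded by
$e^{\delta|s|}|e^{us}|$ times a polynomial in $|s|$. Since $\delta$ is arbitrary,
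it has exponent $u$, uniformly in $\eps$. The map
$\varkappa\mapsto\psi_\varkappa$ extends to a $\Lambda$-linear map on
\eqref{exc}.

Let $\gamma\in H_\nu(\widetilde Y)$ have the image $\sum_u\varkappa_u$ in
\eqref{exc}. Extend each $\varkappa_u$ along its ray to the line
$\re\zeta=-\ell'$, where $\ell'>\ell$. The cycle $\gamma$ is homologous to the sum
of these chains and a chain over the segment of that line joining the ends of the
rays. On this segment $|\zeta|=O(\ell')$. By the estimate above, the integral over
the last chain tends to zero as $\ell'\to\infty$ if $s$ is real and large. Hence
$Z_\gamma=\sum_u\psi_{\varkappa_u}$, which gives (i).

Finally, $H_{\nu-1}(\widetilde Y_\Pi)$ is the homology of one fiber, so it is
finitely generated over $\Lambda_0$. By the Cayley--Hamilton theorem, it is
annihilated by a monic polynomial $p\in\Lambda_0[y]$. By the exact sequence of
the pair, $p\varkappa_u$ is the image of a class in $H_\nu(\widetilde Y)$. The
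period of that class is $p\,\psi_{\varkappa_u}$. This gives (ii).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sP}

Fix $q\in\Qc$, an admissible $\phi$, and $f_1,\dots,f_N$ as in Lemma~\ref{det}.
The map $E\mapsto Z_E$ is injective on $K\otimes\C$. So by Lemma~\ref{PL}(i), the
sum of the groups $K_u$ over all $u\in\C$ is direct. Put
$K'=\bigoplus_{u\in\Sigma}K_u$. It is a $\Z[y^{\pm1}]$-submodule of $K$.

\subsection{Thimbles are $K$-theory classes}

\begin{lem}\label{step}
For every $E\in K$, there is a monic $p_1\in\Z[y]$ such that $p_1E\in K'$.
\end{lem}

\begin{proof}
By Proposition~\ref{per}, there is a product $b_0b_1$ of binomials \eqref{bin}
such that $b_0b_1Z_{c(E)}$ is a period. Here $b_0$ collects the binomials that do
not involve $y$, and $b_1$ collects the others. Proposition~\ref{thim} gives
\begin{equation}\label{dec}
b_0\,b_1\,Z_{c(E)}=\sum_u\psi_u .
\end{equation}

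Near $\eps=0$, the function $b_0$ is a unit times a product of linear forms. By
Lemma~\ref{res}, the left-hand side of \eqref{dec} vanishes on the zero set of
any one of these forms. By Lemma~\ref{PL}(i), each $\psi_u(P)$ vanishes there
separately. Divide by the linear form. By Cauchy's estimates, the quotients still
have exponents $u$, uniformly for small $\eps$. Repeating this, we find that every
$\psi_u/b_0$ is holomorphic at $\eps=0$, and that its restriction $\psi_u^0$ has
exponent $u$. Thus
\[
p_1Z_E=\sum_u\psi_u^0,\qquad p_1=b_1|_{\eps=0}.
\]
Up to a unit of $\Z[y^{\pm1}]$, the element $p_1$ is a monic polynomial.

The left-hand side satisfies the relations \eqref{rel}. Their coefficients are
rational in $s$, and multiplication by a rational function preserves exponents.
By Lemma~\ref{PL}(i) again, each $\psi_u^0$ satisfies \eqref{rel} separately.

By Propositions~\ref{thim}(ii) and~\ref{per}, we have $p\,\psi_u/b_0=Z_c$ for
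some $c\in R^\Tc$. This $c$ is regular by the above and Lemma~\ref{taylor}.
Proposition~\ref{int} now shows that
\[
\psi_u^0=\sum_ig_i(y)\,Z_{E_i},
\]
where each $g_i$ is the quotient of an element of $\Z[y^{\pm1}]$ by a monic
polynomial with integer coefficients.

The $g_i$ have no poles in $\C^\times$. Indeed, let $y_0=\ee(s_0)$. For a large
integer $l$, the functions $\psi^0_u(f_k\Delta)$ are holomorphic at $s_0+l$, and
$\det\mathsf M(s_0+l)\ne0$ by Lemma~\ref{det}(i). By Cramer's rule, the $g_i$ are
regular at $y_0$. Since the denominators are monic, $g_i\in\Z[y^{\pm1}]$.

Hence $\psi_u^0=Z_{E_u}$ with $E_u\in K_u$, and $p_1E=\sum_uE_u$.
\end{proof}

\subsection{Proof of part (i)}
Let $\Sigma_0$ be the finite set of $u\in\Sigma$ with
$0\le\hgt u<2\pi\cos\phi$. It is a set of representatives of $\Sigma$ modulo
$2\pi\ii$. Therefore
\[
K'=\Z[y^{\pm1}]\otimes_\Z\bigoplus_{u\in\Sigma_0}K_u .
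\]
The module $K$ is Noetherian and has no $\Z$-torsion. So the $K_u$ are free of
finite rank. By Lemma~\ref{step}, $K/K'$ is annihilated by a monic polynomial.
Hence bases of the groups $K_u$, $u\in\Sigma_0$, together form a basis
$F_1,\dots,F_N$ of $K'$. The determinant $\mathsf d(y)$ of the inclusion
$K'\subset K$ divides a monic polynomial.

Suppose that $\mathsf d(y_0)=0$ for some $y_0\in\C^\times$. Then there are
constants $a_j\in\C$, not all zero, such that
\[
F=\sum_ja_jF_j=(y-y_0)E,\qquad E\in K\otimes\C .
\]
For every $P$, the quotient $Z_F(P)/(y-y_0)=Z_E(P)$ is holomorphic for
$s\notin(-\infty,1]$ by Lemma~\ref{res}. By Lemma~\ref{PL}(ii), $Z_F(P)=0$. So
$F=0$, which is a contradiction.

Thus $\mathsf d$ is a monomial dividing a monic polynomial, that is,
$\mathsf d=\pm y^k$. Hence $K'=K$. Since the sum of all the $K_u$ is direct,
$K_u=0$ for $u\notin\Sigma$.

\subsection{Proof of part (ii)}
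Let $E\in K_u$ and $F\in K_{u'}$. Consider \eqref{quad} on the ray
$s=-\ii\rho e^{\ii\phi}$, $\rho\to+\infty$. Both $s$ and $-s$ lie in the sector,
and $y\to\infty$. Up to powers of $\rho$, both $|e^{-\pi\ii nms}|$ and
$|\Gamma(ms)\Gamma(-ms)|^n$ behave as $e^{-\pi nm\rho\cos\phi}$. So \eqref{rays}
gives
\[
\chi(E^\vee\otimes F)=O\bigl(e^{\rho(\hgt u'-\hgt u+\delta)}\bigr)
\qquad\text{for every }\delta>0 .
\]
Consequently, every power $y^k$ that occurs in the expansion of
$\chi(E^\vee\otimes F)$ at $y=\infty$ satisfies
\begin{equation}\label{deg}
2\pi k\cos\phi\le\hgt u'-\hgt u .
\end{equation}
If $\hgt u>\hgt u'$, the constant term is absent, and $\langle E,F\rangle=0$.

By \eqref{deg}, the matrix $\bigl(\chi(F_j^\vee\otimes F_k)\bigr)$ is regular at
$y=\infty$. Its value there is block triangular, and the diagonal blocks are the
Gram matrices of the $K_u$, $u\in\Sigma_0$. By Lemma~\ref{BB}(i), its determinant
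is $\pm1$. So every block is unimodular. Multiplication by $y$ is an isometry,
which covers the remaining $u\in\Sigma$.

\subsection{Proof of part (iii)}
Let the joint solution $\sum_jg_j(s)\Psi_{F_j}$ have exponent $u$. By
Lemma~\ref{det}(i), Cramer's rule, and periodicity, the $g_j$ are entire.

Apply \eqref{quad} with $E=F_k$ and $F=\sum_jg_jF_j$. It shows that the $g_j$
grow at most exponentially in two narrow sectors around the directions
$\pm\ii e^{\ii\phi}$. For large $|\im s|$, these sectors contain a full period.
So the $g_j$ are Laurent polynomials in $y$. The solution is therefore $\Psi_E$
with $E\in K\otimes\C$. By part (i) and Lemma~\ref{PL}(i),
$E\in K_u\otimes\C$. The converse is clear. Theorem~\ref{main} is proved. \qed

\end{document}
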